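\documentclass[a4paper,11pt]{amsart}
\usepackage[margin=32mm,bottom=40mm]{geometry}
\usepackage{lmodern}
\usepackage[T1]{fontenc}
\usepackage{amsmath, amsthm, amssymb}
\usepackage[shortlabels]{enumitem}
\usepackage{hyperref}

\newcommand{\FF}{\mathbb{F}}
\newcommand{\mc}{\mathcal}
\newcommand{\one}{\mathbf{1}}
\DeclareMathOperator{\RM}{RM}
\DeclareMathOperator{\dist}{dist}

\theoremstyle{plain}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Corollary}[Theorem]{Corollary}
\newtheorem{Proposition}[Theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{Remark}[Theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title[Locally testable multiplication codes]{Good locally testable multiplication codes\\ over every finite field}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 94B05, Secondary 94B27, 14G17, 05C48}
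\keywords{locally testable codes, Schur powers, Tanner codes, Artin--Schreier towers, Cartier operator}

\begin{abstract}
For every finite field, including $\FF_2$, and every $t$ we construct asymptotically good locally testable codes whose first $t$ Schur powers are contained in asymptotically good locally testable codes. The main step is a lower bound for the rate of Tanner codes on certain $p$-groups of matrices over a skew polynomial ring. We show that this rate stays positive when the local codes are Reed--Solomon codes of length $q$ and of degree only $O(p \log q)$. The codewords are obtained by iterating the Cartier operator in an Artin--Schreier tower.
\end{abstract}

\maketitle

\section{Introduction} \label{sec:intro}

Let $\FF$ be a finite field. A family of linear codes $C \subset \FF^N$ with $N \to \infty$ is \emph{good} if its rate and relative distance are bounded away from zero. A code is \emph{$(K, \kappa)$-testable} if there is a probability distribution on its parity checks of weight at most $K$, such that every word $f$ violates a random check with probability at least $\kappa \cdot \dist(f, C)$. Here $\dist$ is the relative Hamming distance. The \emph{Schur product} $C * C'$ is the span of the coordinatewise products of words of $C$ and~$C'$. Reed--Muller codes of bounded order are testable and behave well under Schur products, which accounts for their role in the theory of probabilistically checkable proofs. Their rate, however, tends to zero. It is natural to ask whether good codes can have both properties.\\

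Good locally testable codes were found by Dinur, Evra, Livne, Lubotzky and Mozes~\cite{DELLM} and by Panteleev and Kalachev~\cite{PK}. As for expander codes~\cite{SS}, their rate is estimated by counting constraints. This requires local codes of high rate, whereas multiplication requires local codes of low rate. Dinur, Liu and Zhang~\cite{DLZ} placed Reed--Solomon codes of length $q$ and degree $d$ on a variant of the coset complexes of Kaufman and Oppenheim~\cite{KO}. They obtained constant rate for $d > 2q/3$ and testability for prime $q$ and $d < q/4$, and asked whether the two can hold together. The algebraic expander codes of \cite{KT} and~\cite{BST} have constant rate for every fixed ratio $d/q$, but their alphabet and locality grow with the length. Good locally testable codes with the multiplication property were recently constructed in~\cite{MatAlg}, within the framework of~\cite{DLZ}, from coset complexes over matrix algebras. This is the earlier result closest to ours.

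Reed--Solomon local codes control the $t$-th Schur power only if the alphabet has more than $t$ elements, and small alphabets present a separate difficulty. Even without any locality, Randriambololona~\cite{Ran1} needed a delicate concatenation to get good binary codes with good squares. He asked in~\cite{Ran2} whether the same is possible for cubes, or for powers of any given order. (See~\cite{SanJose} for the related notion of triorthogonal codes.) We do not know of any previous family of good binary LDPC codes with good cubes.\\

In this paper we show that testability, multiplication of any fixed order and a prescribed alphabet can all be achieved at once.

\begin{Theorem} \label{thm:main}
Let $\FF$ be any finite field and let $t \ge 2$. There exist constants $K, \kappa > 0$ and, for infinitely many $N$, linear codes $C_1 \subset \ldots \subset C_t \subset \FF^N$ containing the constant words, such that:
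\begin{enumerate}[(1)]
\item $C_i * C_j \subset C_{i+j}$ whenever $i + j \le t$,
\item every $C_i$ has rate at least $\kappa$ and relative distance at least $1/K$,
\item every $C_i$ is $(K, \kappa)$-testable.
\end{enumerate}
Each coordinate occurs in a bounded number of the checks used in~(3), and these checks can be listed in time polynomial in $N$.
\end{Theorem}

In particular the Schur powers of $C_1$ of order at most $t$ are good. For $\FF = \FF_2$ the code $C_1$ has rate $2^{-O(t^2 \log^2 t)}$ and relative distance $\Omega(1/(t \log t))$, and it is tested with $O(t \log t)$ queries.\\

Theorem~\ref{thm:main} rests on a bound for the rate of certain Tanner codes. We fix the following notation for the whole paper. Let $p$ be a prime, let $k \ge 2$ and $m \ge n \ge 2$ be integers and put $q := p^n$. We write $\sigma$ for the $p$-th power map, applied to matrices entry by entry. Let $\FF_q\{\tau\}$ be the skew polynomial ring in which $\tau a = a^p \tau$. Consider the $p$-group
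\[
U := 1 + \tau M_k\big(\FF_q\{\tau\}/(\tau^{m+1})\big) = \Big\{ 1 + \sum_{j=1}^m \tau^j h_j : h_j \in M_k(\FF_q) \Big\}
\]
and its subgroup $G := \{ h \in U : h_1 = \ldots = h_{n-1} = 0\}$. Put
\[
e := k^2 (n-1), \qquad d := (3p+1)(e-1).
\]
Then $[U : G] = q^e$. Neither $e$ nor $d$ depends on $m$, which is the parameter that tends to infinity. We call a non-zero matrix $E \in M_k(\FF_q)$ \emph{admissible} if $E \cdot E^{\sigma} = 0$. In this case $u_E(s) := 1 + \tau s E$ defines an embedding of the additive group $\FF_q$ into~$U$.

\begin{Theorem} \label{thm:interpolation}
Every function $G \to \FF_q$ extends to a function $f : U \to \FF_q$ such that, for every $h \in U$ and every admissible $E$, the map $s \mapsto f(h \cdot u_E(s))$ is given by a polynomial of degree at most $d$.
\end{Theorem}

Thus, on any subgroup generated by some of the groups $u_E(\FF_q)$, the Tanner code with Reed--Solomon local codes of degree $d = O(k^2 p \log q)$ has rate at least $q^{-e}$. For $k = 3$ and the matrix units $E_{12}$, $E_{23}$, $E_{31}$ one gets an analogue of the codes of~\cite{DLZ}, with skew polynomials in place of ordinary ones.

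The smallness of $d$ is what allows us to change the alphabet. On passing from $\FF_{2^n}$ to $\FF_2$, polynomials of degree $d$ turn into Boolean polynomials of degree about $\log_2 d$ in $n$ variables. A bound on the degree says nothing about their $t$-fold products, unless $d$ is below roughly $q^{1/t}$. In our case the Boolean degree is $O(\log n)$. This also has the following consequence.

\begin{Corollary} \label{cor:divisible}
For every $t$ there exists a good family of binary locally testable codes, in which all weights are divisible by $2^t$.
\end{Corollary}

The constants in our results are poor, and we do not know whether the rate in Theorem~\ref{thm:main} can be made polynomial in $1/t$. Also, our method relies on the Frobenius twist and gives no information about the original codes of~\cite{DLZ}.

\subsection*{Strategy of the proof of Theorem~\ref{thm:main}}
The first step is Theorem~\ref{thm:interpolation}. We realize $U$ as the set of $\FF_q$-points of an Artin--Schreier tower over the affine space of dimension $e$, in such a way that $G$ is the fibre over the origin and the cosets $h \cdot u_E(\FF_q)$ lie on lines. The tower is a variant of Lang's torsor~\cite{Lang}, and the lines are modelled on the pencils of Moret-Bailly~\cite{MB}. We show that around each line the tower splits over a tube whose width does not depend on $m$. Then we take any regular function with the required values on $G$ and repeatedly apply a twisted Cartier operator. This preserves the values on $G$ and brings the degree on every tube down to $d$. The contracting property of the Cartier operator is well known (cf.~\cite{Anderson}), and so is its use for producing sections with prescribed values (cf.~\cite{Keeler}, \cite{Schwede}).

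In the second step we impose Reed--Muller conditions on both left and right cosets. This is the left--right construction of~\cite{DELLM}, which is a case of the balanced product of~\cite{BE}. It preserves positive rate, because representations of $p$-groups in characteristic $p$ have many fixed vectors. We test the resulting code with the cube test of~\cite{AKKLR}. The number of queries is polynomial in $n$, while the relevant eigenvalue is $O(p^{-n/2})$. Thanks to this gap, a majority vote suffices to prove soundness.

\subsection*{Outline of the paper}
Section~\ref{sec:prelim} collects three standard facts. We construct the tower in Section~\ref{sec:tower} and deduce Theorem~\ref{thm:interpolation} in Section~\ref{sec:cartier}. Section~\ref{sec:expansion} contains the spectral estimate. Theorem~\ref{thm:main} and Corollary~\ref{cor:divisible} are proven in Section~\ref{sec:codes}.

\section{Preliminaries} \label{sec:prelim}

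Let $\FF$ be a field of characteristic $p$. Identify $\FF_q$ with $\FF_p^n$ and denote by $\RM_{\FF}(\rho)$ the space of functions $\FF_q \to \FF$ given by polynomials of total degree at most $\rho$ in the $n$ coordinates. Clearly $\RM_{\FF}(\rho) * \RM_{\FF}(\rho') \subset \RM_{\FF}(\rho + \rho')$.

\begin{Lemma} \label{lem:RM} \mbox{}
\begin{enumerate}[(1)]
\item A function $\phi : \FF_q \to \FF$ lies in $\RM_{\FF}(\rho)$ if and only if for all $s, s_0, \ldots, s_{\rho} \in \FF_q$:
\[
\sum_{I \subset \{0, \ldots, \rho\}} (-1)^{|I|} \, \phi\Big(s + \sum_{i \in I} s_i\Big) = 0.
\]
\item A polynomial in $\FF_q[s]$ of degree less than $p^b$ defines an element of $\RM_{\FF_q}((p-1)b)$.
\end{enumerate}
\end{Lemma}
\begin{proof}
(1) Up to sign, the sum is a $(\rho+1)$-fold finite difference, and each difference lowers the degree. Conversely, write $\phi$ as a polynomial with all exponents less than $p$, and let $c \prod_i x_i^{a_i}$ be a term of maximal total degree. Taking $a_i$ differences in the $i$-th direction for every $i$ gives the constant $c \prod_i a_i! \neq 0$. Hence $\sum_i a_i \le \rho$.

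(2) For $j < p^b$ the monomial $s^j$ is a product of at most $(p-1)b$ of the $\FF_p$-linear functions $s^{p^i}$.
\end{proof}

\begin{Lemma} \label{lem:fixed}
If $H$ is a finite $p$-group and $V$ is a finite dimensional $\FF[H]$-module, then $\dim V^H \ge (\dim V)/|H|$.
\end{Lemma}
\begin{proof}
Choose a linear projection $\pi : V \to V^H$. The kernel of $v \mapsto (\pi(gv))_{g \in H}$ is a submodule with no non-zero fixed vector. Since $H$ is a $p$-group, this kernel is zero.
\end{proof}

The next inequality is due to Fannes, Nachtergaele and Werner~\cite{FNW}.

\begin{Lemma} \label{lem:projections}
Let $P$, $Q$ be orthogonal projections in a Euclidean space, and let $\gamma \ge 0$. Suppose that every eigenvalue of $PQP$ other than $1$ is at most $\gamma^2$. Then $P' := 1 - P$ and $Q' := 1 - Q$ satisfy $P'Q' + Q'P' \ge -\gamma (P' + Q')$.
\end{Lemma}
\begin{proof}
By Jordan's lemma the space is an orthogonal sum of invariant lines and of invariant planes, on which $P$ and $Q$ project onto two lines at an angle $\theta \in (0, \pi/2)$. On an invariant line the claim is clear. On an invariant plane $\cos^2 \theta$ is an eigenvalue of $PQP$, so that $\cos \theta \le \gamma$. There $P' + Q'$ has eigenvalues $1 \pm \cos \theta$, and it remains to note that $P'Q' + Q'P' = (P' + Q')(P' + Q' - 1)$.
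\end{proof}

\section{An Artin--Schreier tower} \label{sec:tower}

Let $\Lambda$ be a commutative $\FF_q$-algebra and let $T$ be a central variable. We let $\sigma$ act on $M_k(\Lambda)[T]/(T^{m+1})$ through the coefficients, keeping $T$ fixed. We call $y = \sum_{j=0}^m y_j T^j$ a \emph{solution over $\Lambda$} if $y_0 = 1$ and
\begin{equation} \label{eqn:tower}
y - y^{\sigma^n} = \sum_{i=1}^{n-1} T^i \, y^{\sigma^{n-i}} A_i
\end{equation}
for some $A_1, \ldots, A_{n-1} \in M_k(\Lambda)$. Put
\[
\Phi_j := \sum_{1 \le i < \min(j, n)} y_{j-i}^{\sigma^{n-i}} A_i.
\]
Comparing the coefficients, we see that~\eqref{eqn:tower} is equivalent to the system:
\begin{alignat}{2}
A_j &= y_j - y_j^{\sigma^n} - \Phi_j \qquad && \textrm{for } 1 \le j < n, \label{eqn:Aj} \\
y_j - y_j^{\sigma^n} &= \Phi_j && \textrm{for } n \le j \le m. \label{eqn:AS}
\end{alignat}
The equations~\eqref{eqn:Aj} express $A_j$ as a polynomial in the entries of $y_1, \ldots, y_j$. Hence $\Phi_j$ is a polynomial in the entries of $y_1, \ldots, y_{j-1}$, and~\eqref{eqn:AS} is a tower of Artin--Schreier equations.

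Let $\mc B$ be the $\FF_q$-algebra generated by the entries of $y_1, \ldots, y_m$ subject to~\eqref{eqn:AS}. Solutions over $\Lambda$ correspond to $\FF_q$-homomorphisms $\mc B \to \Lambda$. Denote by $x_1, \ldots, x_e \in \mc B$ the entries of $y_1, \ldots, y_{n-1}$. Every $h = \sum_j \tau^j h_j \in U$ gives the solution $\sum_j h_j T^j$ over $\FF_q$, with all $A_i = 0$. In this way elements of $\mc B$ define functions $U \to \FF_q$. Every function arises so, since every function on a finite affine space is polynomial. The subgroup $G$ is the common zero set of $x_1, \ldots, x_e$.

For $h \in U$ and any $y \in M_k(\Lambda)[T]/(T^{m+1})$ define
\[
h \cdot y := \sum_{a, b} h_a^{\sigma^{-b}} \, y_b \, T^{a+b}.
\]
For $\Lambda = \FF_q$ and $y \in U$ this is the multiplication of $U$, because $\tau^a h_a \tau^b = \tau^{a+b} h_a^{\sigma^{-b}}$.

\begin{Lemma} \label{lem:action}
If $y$ is a solution over $\Lambda$, then so is $h \cdot y$. The values of $x_1, \ldots, x_e$ at $h \cdot y$ are obtained from their values at $y$ by an invertible affine map defined over $\FF_q$.
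\end{Lemma}
\begin{proof}
The map $y \mapsto h \cdot y$ is additive and commutes with the right multiplication by $M_k(\Lambda)$. Since $\sigma^n$ fixes the matrices $h_a$, for $0 \le i < n$ we have:
\[
h \cdot \big(T^i y^{\sigma^{n-i}}\big) = \sum_{a, b} h_a^{\sigma^{-b-i}} \, y_b^{\sigma^{n-i}} \, T^{a+b+i} = T^i (h \cdot y)^{\sigma^{n-i}}.
\]
Thus $h \cdot y$ satisfies~\eqref{eqn:tower} with the same $A_i$. The second claim holds, since $(h \cdot y)_j - y_j$ is an affine function of $y_1, \ldots, y_{j-1}$.
\end{proof}

If $E$ is admissible, then $1 + sE\,T$ is a solution over $\FF_q[s]$, with $A_1 = (s - s^q)E$ and $A_i = 0$ for $i > 1$. We study the tower in a neighbourhood of this line. Let
\[
\mc O := \FF_q[s][[\xi_1, \ldots, \xi_{e-1}]].
\]
Give $s$ the weight $1$ and every $\xi_i$ the weight $-3p$. For $f \in \mc O$ let $D(f) \in \mathbb Z \cup \{\pm \infty\}$ be the supremum of the weights of the monomials occurring in $f$. The elements with $D(f) < \infty$ form a subring, on which
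\[
D(f + g) \le \max(D(f), D(g)), \qquad D(fg) \le D(f) + D(g), \qquad D(f^p) = p \cdot D(f).
\]
Setting $\xi = 0$ in $f$ gives a polynomial in $s$ of degree at most $D(f)$. In particular $f$ lies in the ideal $(\xi)$ if $D(f) < 0$. For a matrix, $D$ denotes the maximum over its entries. By a \emph{coordinate system} we mean $e$ polynomials of degree one in $s, \xi_1, \ldots, \xi_{e-1}$ that define a bijection $\FF_q^e \to \FF_q^e$.

\begin{Proposition} \label{prop:tube}
For every $h \in U$ and every admissible $E$ there exists an $\FF_q$-homomorphism $\varphi : \mc B \to \mc O$ such that:
\begin{enumerate}[(1)]
\item $\varphi(x_1), \ldots, \varphi(x_e)$ is a coordinate system,
\item $D(\varphi(f)) < \infty$ for every $f \in \mc B$,
\item for $f \in \mc B$, the polynomial $\varphi(f)|_{\xi = 0}$ takes the value $f(h \cdot u_E(s))$ at every $s \in \FF_q$.
\end{enumerate}
\end{Proposition}
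\begin{proof}
By Lemma~\ref{lem:action} we may assume that $h = 1$. Choose matrices $\delta_1, \ldots, \delta_{n-1}$, whose entries are linear forms in $\xi$, in such a way that the entries of $sE + \delta_1, \delta_2, \ldots, \delta_{n-1}$ form a coordinate system. This is possible, as $E \neq 0$. Note that $D(\delta_j) \le -3p$ for $j < n$. It suffices to find $\delta_n, \ldots, \delta_m \in M_k(\mc O)$ with $D(\delta_j) \le -2p$, for which
\[
y = 1 + sE \, T + \sum_{j=1}^m \delta_j T^j
\]
is a solution. For such $y$ we have $\Phi_j = \Phi_j' + \Phi_j''$, where
\[
\Phi_j' := \begin{cases} s^{p^{n-j+1}} E^{\sigma^{1-j}} A_{j-1}, & 2 \le j \le n, \\ 0, & \textrm{otherwise,} \end{cases}
\qquad
\Phi_j'' := \sum_{1 \le i < \min(j, n)} \delta_{j-i}^{\sigma^{n-i}} A_i.
\]

\noindent \textbf{Step I:} the matrices $A_j$ given by~\eqref{eqn:Aj} satisfy, for $1 \le j < n$:
\begin{equation} \label{eqn:A_bounds}
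D(A_j) \le p^{n-j+1} \quad \textrm{ and } \quad D\big(E^{\sigma^{-j}} A_j\big) \le -3p.
\end{equation}
Admissibility gives $E^{\sigma^{-j}} E^{\sigma^{1-j}} = 0$ for every $j$. Hence~\eqref{eqn:A_bounds} holds for the matrix $A_1 = (s - s^q)E + \delta_1 - \delta_1^{\sigma^n}$. Let $2 \le j < n$ and assume~\eqref{eqn:A_bounds} for smaller indices. Then
\begin{equation} \label{eqn:Phi_prime}
D(\Phi_j') \le p^{n-j+1} - 3p \quad \textrm{ and } \quad E^{\sigma^{-j}} \Phi_j' = 0.
\end{equation}
The $i$-th term of $\Phi_j''$ satisfies
\[
D\big(\delta_{j-i}^{\sigma^{n-i}} A_i\big) \le -3p \cdot p^{n-i} + p^{n-i+1} = -2p^{n-i+1} \le -3p.
\]
Since $A_j = \delta_j - \delta_j^{\sigma^n} - \Phi_j' - \Phi_j''$, both inequalities in~\eqref{eqn:A_bounds} follow.\\

\noindent \textbf{Step II:} we construct $\delta_j$ for $j \ge n$.\\
Suppose that $\delta_1, \ldots, \delta_{j-1}$ are given and all of them satisfy $D \le -2p$. By Step~I, the $i$-th term of $\Phi_j''$ satisfies
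\[
D\big(\delta_{j-i}^{\sigma^{n-i}} A_i\big) \le -2p \cdot p^{n-i} + p^{n-i+1} = -p^{n-i+1} \le -p^2 \le -2p.
\]
Step~I also gives $D(\Phi_n') \le p - 3p$, while $\Phi_j' = 0$ for $j > n$. Therefore $D(\Phi_j) \le -2p$. In particular the entries of $\Phi_j$ lie in $(\xi)$, so the series
\[
\delta_j := \Phi_j + \Phi_j^{\sigma^n} + \Phi_j^{\sigma^{2n}} + \ldots
\]
converges $\xi$-adically. Its sum solves~\eqref{eqn:AS} and satisfies $D(\delta_j) \le -2p$.
\end{proof}

\begin{Remark}
The matrix $A_1$ has degree $q$ along the line, so one might expect that the variables $\xi_i$ need a weight of order $-q$. The proof shows why $-3p$ is enough. In~\eqref{eqn:tower} the large part of $A_i$ is either annihilated by a conjugate of $E$, or multiplied by the $p^{n-i}$-th power of a small quantity.
\end{Remark}

\section{The Cartier operator} \label{sec:cartier}

Every $f \in \mc B$ can be written in the form
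\begin{equation} \label{eqn:decomposition}
f = \sum_{\alpha \in \{0, \ldots, q-1\}^e} f_{\alpha}^q \cdot x^{\alpha}, \qquad f_{\alpha} \in \mc B.
\end{equation}
Indeed, such sums form the subalgebra generated by $x_1, \ldots, x_e$ and all $q$-th powers. By induction on $j$, this subalgebra contains the entries of $y_j = y_j^{\sigma^n} + \Phi_j$ for $j \ge n$. For every $f$ fix an expression~\eqref{eqn:decomposition} and put $\psi(f) := f_0$.

\begin{Proposition} \label{prop:contraction}
Let $f \in \mc B$.
\begin{enumerate}[(1)]
\item The functions $f$ and $\psi(f)$ agree on $G$.
\item For every $\varphi$ as in Proposition~\ref{prop:tube}:
\[
D(\varphi(\psi(f))) - d \le \frac{1}{q} \big( D(\varphi(f)) - d \big).
\]
\end{enumerate}
\end{Proposition}

Theorem~\ref{thm:interpolation} is a quick consequence of this result.

\begin{proof}[Proof of Theorem~\ref{thm:interpolation}]
Choose $f \in \mc B$ with the required values on $G$. For each of the finitely many pairs $(h, E)$ choose $\varphi$ as in Proposition~\ref{prop:tube}. Since $D(\varphi(f)) < \infty$, for $l$ large enough we have $D(\varphi(\psi^l(f))) < d + 1$ for all these $\varphi$. Thus the polynomials $\varphi(\psi^l(f))|_{\xi = 0}$ have degree at most $d$. By Proposition~\ref{prop:tube}~(3) and Proposition~\ref{prop:contraction}~(1), the function defined by $\psi^l(f)$ is the desired extension.
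\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:contraction}]
(1) All $x_i$ vanish at $g \in G$. Hence $f(g) = f_0(g)^q = f_0(g)$.

(2) Write $v = (s, \xi_1, \ldots, \xi_{e-1})$ and $\one = (1, \ldots, 1)$. The Cartier operator is the map
\[
\mc C : \mc O \to \mc O, \qquad \sum_J c_J \, v^J \mapsto \sum_J c_{qJ + (q-1)\one} \, v^J.
\]
It is $\FF_q$-linear and satisfies $\mc C(a^q b) = a \cdot \mc C(b)$. Put $w_i := \varphi(x_i)$. We claim that for $\beta \in \{0, \ldots, q-1\}^e$:
\begin{equation} \label{eqn:C_on_monomials}
\mc C(w^{\beta}) = \begin{cases} 1, & \beta = (q-1)\one, \\ 0, & \textrm{otherwise.} \end{cases}
\end{equation}
Indeed, $w^{\beta}$ is a polynomial in $v$ of total degree at most $e(q-1)$, so $\mc C(w^{\beta})$ is its coefficient at $v^{(q-1)\one}$. Recall that $\sum_{a \in \FF_q} a^j$ equals $-1$ if $j$ is a positive multiple of $q - 1$, and vanishes for all other $j \ge 0$. Hence this coefficient is $(-1)^e \sum_{v \in \FF_q^e} w(v)^{\beta}$. As $v \mapsto w(v)$ is a bijection, the same power sums give~\eqref{eqn:C_on_monomials}.

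If $1 \le \alpha_i \le q-1$, then $w_i^{\alpha_i + q - 1} = w_i^q \cdot w_i^{\alpha_i - 1}$ with $\alpha_i - 1 \neq q - 1$. Thus~\eqref{eqn:C_on_monomials} shows that $\mc C(w^{\alpha + (q-1)\one})$ equals $1$ for $\alpha = 0$ and vanishes for the other $\alpha$ in~\eqref{eqn:decomposition}. Therefore
\[
\varphi(\psi(f)) = \mc C\big( \varphi(f) \cdot w^{(q-1)\one} \big).
\]
Suppose that a monomial of weight $a$ occurs on the left hand side. Then a monomial of weight $qa + (q-1)(1 - 3p(e-1))$ occurs in $\varphi(f) \cdot w^{(q-1)\one}$. Since $D(w_i) \le 1$, we obtain:
\[
qa \le D(\varphi(f)) + (q-1)\big(e - 1 + 3p(e-1)\big) = D(\varphi(f)) + (q-1)d. \qedhere
\]
\end{proof}

\section{Expansion} \label{sec:expansion}

From now on $k = 3$. A \emph{flag} is a pair $(\langle v \rangle, \langle w \rangle)$, where $v$ is a non-zero column vector and $w$ is a non-zero row vector of length $3$ over $\FF_q$, such that $w \cdot v^{\sigma} = 0$. Flags correspond to incident point--line pairs in the projective plane over $\FF_q$. For each flag fix the representatives $v$, $w$, and identify the flag with the admissible matrix $E = vw$. The subgroup $P_E := u_E(\FF_q)$ does not depend on this choice. Let $\mc E$ be the set of flags and let $H \le U$ be the subgroup generated by $P_E$ for $E \in \mc E$.

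The group $H$ contains $1 + \tau E_{ij}$ for all $i \neq j$. For distinct $i, j, l$ the commutator of $1 + \tau^a E_{ij}$ and $1 + \tau E_{jl}$ is $1 + \tau^{a+1} E_{il}$. Hence $H$ contains $1 + \tau^a E_{12}$ for $1 \le a \le m$, and
\begin{equation} \label{eqn:size}
|H| \ge p^m.
\end{equation}
Let $\mu$ be the uniform measure on $H$. Let $\nu$ be the law of a uniform element of $P_E$, where $E \in \mc E$ is uniform. Put $\lambda := 2/\sqrt q$. The proof below uses the method of angles between invariant subspaces, cf.~\cite{DJ}.

\begin{Proposition} \label{prop:mixing}
Let $S \subset H$, and let $x$, $g$ be independent with laws $\mu$ and $\nu$. Then both $\Pr[x \in S, \, xg \in S]$ and $\Pr[x \in S, \, gx \in S]$ are at most $\mu(S)^2 + \lambda \, \mu(S)$.
\end{Proposition}
\begin{proof}
Consider three orthogonal projections on the space of real functions $F(x, E)$ on $H \times \mc E$, equipped with the uniform measure. The projection $\Pi_0$ averages over the coset $xP_E$ and keeps $E$ fixed. The projections $\Pi_1$ and $\Pi_2$ keep $x$ fixed and average over the flags with the same $\langle w \rangle$ and the same $\langle v \rangle$ respectively. We check that each pair satisfies the assumption of Lemma~\ref{lem:projections} with $\gamma := (q+1)^{-1/2}$.

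Any two lines of a projective plane meet in one point. It follows that the non-zero eigenvalues of $\Pi_1 \Pi_2 \Pi_1$ are $1$ and $q/(q+1)^2$.

The image of $\Pi_1$ consists of the functions of $(x, \langle w \rangle)$. For a fixed $w$, the map $v \mapsto 1 + \tau v w$ embeds the plane $V = \{ v : w \cdot v^{\sigma} = 0\}$ into $H$ as a subgroup. It sends the $q+1$ lines of $V$ through the origin to the corresponding groups $P_E$. On the functions on a coset of $V$, the operator $\Pi_1 \Pi_0 \Pi_1$ is the mean of the averaging operators along these lines. A non-trivial character of $V$ is trivial on exactly one of the lines. Hence the non-zero eigenvalues are $1$ and $1/(q+1)$. The same argument with the plane $\{w : w \cdot v^{\sigma} = 0\}$ applies to $\Pi_2 \Pi_0 \Pi_2$.

Let $\Delta := \sum_i (1 - \Pi_i)$. Expanding the square and applying Lemma~\ref{lem:projections} to the three pairs, we get $\Delta^2 \ge (1 - 2\gamma) \Delta$. A function in the kernel of $\Delta$ does not depend on the flag and is invariant under all $P_E$, so it is constant. Thus $\Delta \ge 1 - 2\gamma \ge 1 - \lambda$ on functions of mean zero. For $F(x, E) = f(x)$ we have $\langle \Delta F, F \rangle = \|f\|^2 - \mathbb E[f(x) f(xg)]$. Therefore
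\[
\mathbb E[f(x) f(xg)] \le \lambda \|f\|^2
\]
for every $f$ of mean zero. The first bound follows on taking $f = \one_S - \mu(S)$. The second one is the first bound for $S^{-1}$, since $\nu$ is invariant under inversion.
\end{proof}

\section{Locally testable codes} \label{sec:codes}

Let $\FF$ be a finite field of characteristic $p$. For $\rho \ge 0$ let $C_{\FF}(\rho)$ be the space of functions $f : H \to \FF$ such that both maps
\[
s \mapsto f(x \cdot u_E(s)) \quad \textrm{ and } \quad s \mapsto f(u_E(s) \cdot x)
\]
lie in $\RM_{\FF}(\rho)$ for all $x \in H$ and $E \in \mc E$. These codes are nested, contain the constants and satisfy
\begin{equation} \label{eqn:mult}
C_{\FF}(\rho) * C_{\FF}(\rho') \subset C_{\FF}(\rho + \rho').
\end{equation}

A \emph{cube} is a tuple $c = (E, s_0, \ldots, s_{\rho}) \in \mc E \times \FF_q^{\rho+1}$. For $I \subset \{0, \ldots, \rho\}$ put $c_I := u_E(\sum_{i \in I} s_i)$. Note that $c_{\varnothing} = 1$, and that for a uniformly random cube and $I \neq J$ the element $c_I^{-1} c_J$ has law $\nu$. For $f : H \to \FF$ define:
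\[
R_f(x, c) := \sum_I (-1)^{|I|} f(x c_I), \qquad L_f(x, c) := \sum_I (-1)^{|I|} f(c_I x).
\]
By Lemma~\ref{lem:RM}~(1), these linear forms are a system of parity checks for $C_{\FF}(\rho)$. In all the probabilities below, $x \in H$ and the cubes $c$, $c'$ are uniform and independent. Put
\[
\varepsilon(f) := \Pr[R_f(x, c) \neq 0] + \Pr[L_f(x, c) \neq 0].
\]
Finally, let $b$ be the least integer with $p^b > d$ and let $r := (p-1)b$.

\begin{Lemma} \label{lem:rate}
The code $C_{\FF}(r)$ has rate at least $q^{-2e}$.
\end{Lemma}
\begin{proof}
The parity checks have integer coefficients, so the dimension is the same for all fields of characteristic $p$. We may thus take $\FF = \FF_q$. Let $Z$ be the space of functions $f : H \to \FF_q$ for which all the maps $s \mapsto f(x \cdot u_E(s))$ lie in $\RM_{\FF_q}(r)$. By Theorem~\ref{thm:interpolation} and Lemma~\ref{lem:RM}~(2), every function on $H \cap G$ extends to an element of $Z$. Hence $\dim Z \ge |H \cap G| \ge q^{-e} |H|$.

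The $p$-group $H$ acts on $Z$ by left translations. Lemma~\ref{lem:fixed} for the diagonal action on $Z \otimes Z$ yields $\dim (Z \otimes Z)^H \ge q^{-2e} |H|$. Viewed as a function on $H \times H$, an invariant tensor is of the form $F(x, x') = f(x^{-1} x')$ for a unique $f : H \to \FF_q$. We have:
\[
f(x \cdot u_E(s)) = F(1, \, x \cdot u_E(s)), \qquad f(u_E(s) \cdot x) = F(u_E(-s), \, x).
\]
Since $F$ lies in $Z$ as a function of either variable, $f \in C_{\FF_q}(r)$.
\end{proof}

\begin{Proposition} \label{prop:test}
Let $K := 2^{\rho+1}$ and suppose that $1000 K^4 \lambda \le 1$. Then:
\begin{enumerate}[(1)]
\item the relative distance of $C_{\FF}(\rho)$ is at least $1/K$,
\item every $f : H \to \FF$ satisfies $\varepsilon(f) \ge \varepsilon_0 \cdot \dist(f, C_{\FF}(\rho))$, where
\[
\varepsilon_0 := \frac{\lambda}{11 K^2 \cdot |\mc E| \cdot q^{\rho+1}}.
\]
\end{enumerate}
\end{Proposition}

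Let us first deduce the results stated in the introduction.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
We have $d = (3p+1)(9n - 10) < 32pn$. Hence $2^b \le p^b \le pd < 32p^2 n$ and
\[
K := 2^{tr+1} \le 2 \cdot (32 p^2 n)^{t(p-1)}.
\]
This bound is polynomial in $n$, whereas $\lambda = 2p^{-n/2}$. So we can fix $n = O_p(t \log t)$ for which $1000 K^4 \lambda \le 1$. For every $m \ge n$ put $N := |H|$ and $C_i := C_{\FF}(ir)$ for $1 \le i \le t$. By~\eqref{eqn:size}, $N$ tends to infinity with $m$.

Part~(1) is~\eqref{eqn:mult}. Part~(2) follows from Lemma~\ref{lem:rate} and Proposition~\ref{prop:test}~(1). To test $C_i$, choose $x$ and $c$ at random and check one of the forms $R_f(x, c)$, $L_f(x, c)$, each with probability $1/2$. This reads at most $K$ coordinates and rejects with probability $\varepsilon(f)/2$. Thus part~(3) follows from Proposition~\ref{prop:test}~(2), as $\varepsilon_0$ does not depend on~$m$. The number of cubes does not depend on $m$ either, so each coordinate occurs in a bounded number of checks. Finally, $H$ can be enumerated from its generators in time polynomial in $N$, since $m \le \log_p N$.
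\end{proof}

For $p = 2$ this proof gives $2^{r+1} < 256n$ and $q^{-2e} > 2^{-18n^2}$. These are the bounds for $C_1$ mentioned after Theorem~\ref{thm:main}.

\begin{proof}[Proof of Corollary~\ref{cor:divisible}]
We may assume that $t \ge 2$. Take the above codes $C_1$ for $\FF = \FF_2$. The choice of $n$ gives $2^{n/2} > K^4 > 2^{4tr}$, so that $n/r > 8t$. By a theorem of Ax~\cite{Ax}, a polynomial of degree at most $r$ over $\FF_2$ takes each value on $\FF_2^n$ a number of times divisible by $2^{\lceil n/r \rceil - 1}$. Apply this to the restrictions of a codeword to the cosets of a fixed group $P_E$ and add up.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:test}]
(1) Let $S$ be the support of a non-zero codeword. If $x \in S$, then for every cube $c$ there is $I \neq \varnothing$ with $x c_I \in S$. Proposition~\ref{prop:mixing} gives $\mu(S) \le (K-1)(\mu(S)^2 + \lambda \mu(S))$. Hence $\mu(S) \ge \frac{1}{K-1} - \lambda \ge \frac 1K$.\\

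(2) The claim is trivial if $\varepsilon(f) > \varepsilon_0$. Suppose that $0 < \varepsilon := \varepsilon(f) \le \varepsilon_0$. We will find $f'$ with
\begin{equation} \label{eqn:goal}
\dist(f, f') \le 2 \varepsilon \quad \textrm{ and } \quad \varepsilon(f') \le \varepsilon/2.
\end{equation}
This suffices. Indeed, $\varepsilon(\cdot)$ takes finitely many values, so by iterating we reach a codeword at distance at most $4\varepsilon \le \varepsilon/\varepsilon_0$ from $f$.

Let $a_L(x)$ be the value that $L_f(x, c)$ takes for more than half of the cubes $c$, and let $a_L(x) := 0$ if there is no such value. Define $a_R(x)$ in the same way using $R_f$. We take $f' := f - a_L$. The first inequality in~\eqref{eqn:goal} follows from Markov's inequality. The proof of the second one is based on the identity
\begin{equation} \label{eqn:square}
\sum_J (-1)^{|J|} R_f(c'_J x, \, c) = \sum_{I, J} (-1)^{|I| + |J|} f(c'_J \, x \, c_I) = \sum_I (-1)^{|I|} L_f(x c_I, \, c').
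\end{equation}
We proceed in three steps. Put $\beta := 22 K^3 \lambda \varepsilon$.\\

\noindent \textbf{Step I:} we define two events of probability at most $\beta$.\\
Let
\[
S := \Big\{ x \in H : \Pr_c[R_f(x, c) \neq 0] + \Pr_c[L_f(x, c) \neq 0] > \tfrac{1}{10K} \Big\}.
\]
Then $\mu(S) \le 10K\varepsilon \le \lambda$, and both $a_L$ and $a_R$ vanish outside $S$. For a cube $c$ let
\[
W_c := \{ x \in H : R_f(x, c) \neq 0 \textrm{ or } x c_I \in S \textrm{ for some } I \}.
\]
The mean of $\mu(W_c)$ over all cubes is at most $\varepsilon + K \mu(S) \le 11 K^2 \varepsilon$. There are $|\mc E| \cdot q^{\rho+1}$ cubes, so the choice of $\varepsilon_0$ gives $\mu(W_c) \le \lambda$ for every $c$. Let $\mc X_R$ be the following event for $(x, c, c')$:
\[
x \in W_c \quad \textrm{ and } \quad R_f(c'_J x, \, c) \neq 0 \textrm{ for some } J \neq \varnothing.
\]
It implies that $x$ and $c'_J x$ both lie in $W_c$. Applying Proposition~\ref{prop:mixing} for each fixed $c$ and $J$, we obtain
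\[
\Pr[\mc X_R] \le K \cdot 2\lambda \cdot 11 K^2 \varepsilon = \beta.
\]
Exchanging left with right and $c$ with $c'$ defines an event $\mc X_L$ with $\Pr[\mc X_L] \le \beta$.\\

\noindent \textbf{Step II:} both $\Pr[R_{f - a_L}(x, c) \neq 0]$ and $\Pr[L_{f - a_R}(x, c) \neq 0]$ are at most $11\beta$.\\
By symmetry it suffices to treat the first probability. Discard the pairs $(x, c)$ such that $x c_I \in S$ for two different sets $I$. By Proposition~\ref{prop:mixing} their proportion is at most $\binom K2 \cdot 2\lambda \mu(S) \le \beta$. Discard also the pairs with $\Pr_{c'}[\mc X_R] > 1/10$, whose proportion is at most $10 \beta$. We show that $R_{f - a_L}(x, c) = 0$ for each remaining pair.

If $x \notin W_c$, then $R_f(x, c) = 0$ and $a_L$ vanishes at all the points $x c_I$. Suppose that $x \in W_c$, and choose $I_0$ such that $x c_I \notin S$ for $I \neq I_0$. For at least $8/10$ of the cubes $c'$, the event $\mc X_R$ fails and $L_f(x c_I, c') = 0$ for all $I \neq I_0$. For these $c'$ the identity~\eqref{eqn:square} reads
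\[
R_f(x, c) = (-1)^{|I_0|} L_f(x c_{I_0}, \, c').
\]
Hence $a_L(x c_{I_0}) = (-1)^{|I_0|} R_f(x, c)$, while $a_L(x c_I) = 0$ for $I \neq I_0$. So $R_{f - a_L}(x, c) = 0$ in both cases.\\

\noindent \textbf{Step III:} $\Pr[a_L(x) \neq a_R(x)] \le 8\beta$.\\
Discard the points $x$ with $\Pr_{c, c'}[\mc X_R \cup \mc X_L] \ge 1/4$. Their proportion is at most $8\beta$. Let $x$ be any other point. If $x \notin S$, then $a_L(x) = a_R(x) = 0$. Suppose that $x \in S$. Then $x$ lies in every $W_c$, and in the corresponding sets used to define $\mc X_L$. So if neither $\mc X_R$ nor $\mc X_L$ occurs, the identity~\eqref{eqn:square} reduces to $R_f(x, c) = L_f(x, c')$. These two independent random variables therefore agree with probability greater than $3/4$. It follows that each of them takes some value with probability greater than $3/4$. The two values coincide, as otherwise the variables would differ with probability greater than $9/16$. Thus $a_L(x) = a_R(x)$.\\

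To conclude, note that $L_{f - a_L}(x, c)$ can differ from $L_{f - a_R}(x, c)$ only if $a_L \neq a_R$ at one of the $K$ points $c_I x$. Steps II and III give:
\[
\varepsilon(f') \le 11\beta + 11\beta + 8K\beta \le 19K\beta = 418 K^4 \lambda \varepsilon \le \varepsilon/2.
\]
This proves~\eqref{eqn:goal}.
\end{proof}

\end{document}
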